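\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}\def\P{\mathbb P}
\def\W{\mathscr W}\def\F{\mathscr F}
\def\d{\mathrm d}\def\e{\mathrm e}\def\tr{\operatorname{tr}}
\def\vv{\varepsilon}\def\nn{\nabla}\def\UC{\mathrm{UC}}

\title{\bf Non-Fattening of Stochastic Mean Curvature Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A level set flow is said to fatten if the moving front acquires interior points, in which case it does not determine a unique geometric evolution. We prove that mean curvature flow forced by a white-in-time noise of any positive intensity almost surely never fattens. This holds in every dimension, through all singularities, and from every porous initial front, in particular from every finite union of compact Lipschitz hypersurfaces. The proof adapts the coupling by change of measure of [F.-Y. Wang, Discrete Contin. Dyn. Syst. 35(2015), 5239--5253], and also gives H\"older dependence on the data with an explicit exponent. The result covers anisotropic flows, a noise with space-dependent amplitude, and fractional noise of Hurst index $H\le\frac12$. Finally, we show that it fails for $H>\frac12$, and that porosity cannot be replaced by emptiness of the interior.
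\end{abstract}

\section{Introduction}

Mean curvature flow can lose uniqueness at a singularity. In the level set formulation \cite{CGG,ES} one solves
$$\partial_tu=|\nn u|\,{\rm div}\Big(\frac{\nn u}{|\nn u|}\Big),$$
where $u_0$ is the signed distance to a front $\Gamma_0\subset\R^n$, and one puts $\Gamma_t:=\{u_t=0\}$. (Throughout, $u_t$ means $u(t,\cdot)$.) The function $u$ is unique, but $\Gamma_t$ may acquire interior points, and then different evolutions fit between $\{u_t>0\}$ and $\{u_t\ge0\}$. This is called fattening. It occurs for crossing curves \cite{ES}, for two circles pushed together by a forcing term \cite{BP}, and for some smooth closed surfaces in $\R^3$ \cite{IW}. At most countably many levels of $u$ fatten, but to exclude fattening of a prescribed level one needs hypotheses on the initial surface or on the singularities, see \cite{BSS,HW,CHH}.

Now add a white noise to the normal velocity:
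\begin{equation}\label{1.1}
\d u=|\nn u|\,{\rm div}\Big(\frac{\nn u}{|\nn u|}\Big)\d t+\sigma|\nn u|\circ\d W_t,
\end{equation}
where $\sigma>0$ and $W$ is a real Brownian motion. This motion is the sharp interface limit of the randomly forced Allen--Cahn equation \cite{Fu,We,LS20}. Lions and Souganidis \cite{LS98} showed that \eqref{1.1} has a pathwise solution, and Chambolle and Novaga \cite{CN} studied variational approximations and comparison principles for such rough forcing terms.

The question whether the noise removes fattening goes back to Dirr, Luckhaus and Novaga \cite{DLN} and to Souganidis and Yip \cite{SY}. They studied particular planar configurations, notably two touching circles. They showed that a vanishing noise selects the extremal deterministic evolutions, and obtained partial results at fixed intensity. To our knowledge, however, no general non-fattening theorem for \eqref{1.1} is available, even for smooth closed surfaces in $\R^3$.

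The purpose of this paper is to prove such a theorem. For every $n$, every $\sigma>0$ and every porous $\Gamma_0$ (Definition \ref{D}), we show that almost surely $\Gamma_t$ has empty interior for all $t$, and
\begin{equation}\label{1.2}
\{u=0\}=\partial\{u>0\}=\partial\{u<0\}\quad\text{is a null set in }(0,\infty)\times\R^n.
\end{equation}
Thus the innermost and outermost evolutions coincide for all time. No information on the singularities is used.

The method comes from Wang's work \cite{W15} on monotone SPDEs, which builds on the coupling by change of measure of \cite{ATW,W07}. There a drift forces two solutions to meet at a given time, and an a priori bound on their distance makes the second moment of the Girsanov density bounded independently of the starting points. In \eqref{1.1} the noise is one-dimensional, and we do not try to make two fronts meet. We use the drift to make the inner evolution \emph{cross} the outer one. At scale $r$ this takes a displacement of order $r$ in a time of order $r^2$, so the second moment of the density is bounded independently of $r$, while the displacement tends to zero. The uniform exponential convergence of \cite{W15} has a counterpart in logarithmic time, which is a H\"older estimate. Two related ideas should be credited: Girsanov's theorem is combined with comparison to prove pathwise uniqueness in \cite{GP}, and couplings that exchange the order of two solutions are used to prove ergodicity in \cite{BS}.

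Section 2 contains a general theorem for order preserving flows. We apply it to \eqref{1.1} and its anisotropic versions in Section 3, and to a space-dependent noise in Section 4. Section 5 gives two counterexamples that delimit the hypotheses.

\section{A general result}

Let $(M,d)$ be a complete connected Riemannian manifold with volume $|\cdot|$. Let $\UC(M)$ be the space of uniformly continuous functions on $M$, and put $d_z:=d(z,\cdot)$. Let $\W$ be the space of continuous paths $w:[0,\infty)\to\R$ with $w_0=0$, with the topology of locally uniform convergence. We write
$$\|w\|_t:=\max_{s\le t}|w_s|,\qquad \underline w_t:=\min_{s\le t}w_s,\qquad \theta_sw:=w_{s+\cdot}-w_s.$$
Consider maps $S_t^w:\UC(M)\to\UC(M)$, for $t\ge0$ and $w\in\W$, with the following properties for some constants $\kappa,\vv_1>0$.
\begin{enumerate}
\item[{\bf(A1)}] (Flow) $S_0^w$ is the identity, $S^w_{s+t}=S_t^{\theta_sw}S_s^w$, and $(w,t,x)\mapsto S_t^wf(x)$ is continuous for each $f$.
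\item[{\bf(A2)}] (Comparison and relabelling) If $f\le g$, then $S_t^wf\le S_t^wg$. If $\varphi:\R\to\R$ is non-decreasing and Lipschitz, then $S_t^w(\varphi\circ f)=\varphi\circ S_t^wf$.
\item[{\bf(A3)}] (Motion of balls) If $t+\|w\|_t\le\vv_1$ and $x,z\in M$, then both $S_t^w(-d_z)(x)$ and $-S_t^{-w}(d_z)(x)$ are at least
$$\min\{\underline w_t,\ w_t-d(x,z)\}-\kappa\sqrt t.$$
\end{enumerate}

\begin{defn}\label{D}
Let $L\ge1$. A non-empty closed set $\Gamma_0\subset M$ is \emph{$L$-porous at scale $r$} if for every $x\in M$ there is $z\in M$ with $d(x,z)\le Lr$ and $d(z,\Gamma_0)\ge r$. It is \emph{porous} if, for some $L$, this holds for all sufficiently small $r>0$.
\end{defn}

In $\R^n$, Lipschitz graphs and Ahlfors regular sets of dimension less than $n$ are porous, and so are closed subsets and finite unions of porous sets. Hence crossings, tangencies, conical points and many fractals are allowed.

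Fix a continuous function $u_0$ with $|u_0|=d(\cdot,\Gamma_0)$. Its sign on each component of $M\setminus\Gamma_0$ is arbitrary. It is $1$-Lipschitz, because a geodesic between points of opposite sign meets $\Gamma_0$. The driving path is
$$\xi:=m+\sigma B,$$
where $m\in\W$ is deterministic and Lipschitz, $\sigma>0$, and $B$ is a fractional Brownian motion of Hurst index $H\in(0,1)$. For $H=\frac12$ we write $B=W$. Put
$$u_t^w:=S_t^wu_0,\qquad u:=u^\xi,\qquad \Gamma_t:=\{u_t=0\}.$$
Our main theorem reads as follows.

\begin{thm}\label{T1}
Assume {\bf(A1)}--{\bf(A3)} and $H\le\frac12$. Suppose that, for some $L$, the set $\Gamma_0$ is $L$-porous along a sequence of scales $r_k\downarrow0$. Then for every non-empty compact $K\subset(0,\infty)\times M$,
\begin{equation}\label{2.1}
\P\big(\max_Ku=0\big)=\P\big(\min_Ku=0\big)=0.
\end{equation}
Consequently, $\P(|\Gamma_t|=0)=1$ for every $t>0$, and almost surely:
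\begin{enumerate}
\item[$(1)$] in $(0,\infty)\times M$, the set $\{u=0\}$ is null and equals both $\partial\{u>0\}$ and $\partial\{u<0\}$;
\item[$(2)$] $\Gamma_t$ has empty interior for all $t\ge0$.
\end{enumerate}
\end{thm}

\begin{proof} The proof has four steps.

\medskip
Step 1. Say that a pair of paths $(w,w')$ is \emph{crossed at time $\tau$ with gap $\delta>0$} if
\begin{equation}\label{2.2}
\text{for every }x\in M,\qquad u^w_\tau(x)\ge\delta\quad\text{or}\quad u_\tau^{w'}(x)\le-\delta.
\end{equation}
We claim that if, in addition, $\theta_\tau w=\theta_\tau w'$, then the pair is crossed with gap $\delta$ at every $t\ge\tau$. Indeed, suppose that $c:=u_t^{w'}(x)>-\delta$, and put
$$\varphi(s):=1\wedge\frac{(s+\delta)^+}{c+\delta},\qquad \psi(s):=1\wedge\frac{s^+}\delta.$$
By \eqref{2.2}, $\varphi\circ u_\tau^{w'}\le\psi\circ u_\tau^w$. Applying $S_{t-\tau}^{\theta_\tau w}$ and using {\bf(A1)} and {\bf(A2)}, we get $1=\varphi(c)\le\psi(u_t^w(x))$. Thus $u_t^w(x)\ge\delta$, as claimed.

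Next we give a criterion for crossing. Choose $\bar r>0$ with $\bar r^2/(16\kappa^2)+(L+1)\bar r\le\vv_1$. Call a path $v$ \emph{$r$-steep at time $\tau$} if
$$\kappa\sqrt\tau\le\frac r4,\qquad -\frac r4\le v\le(L+1)r\ \text{ on }[0,\tau],\qquad v_\tau\ge Lr-\frac r4.$$
If $r\le\bar r$ and $\Gamma_0$ is $L$-porous at scale $r$, then
\begin{equation}\label{2.3}
w\text{ and }-w'\text{ are $r$-steep at }\tau\ \Longrightarrow\ (w,w')\text{ is crossed at $\tau$ with gap }\tfrac r2.
\end{equation}
To see this, fix $x$ and take $z$ as in Definition \ref{D}. If $u_0(z)\ge r$, then $u_0\ge r-d_z$, so {\bf(A2)} and {\bf(A3)} give $u_\tau^w(x)\ge r-\frac r4-\frac r4$. Otherwise $u_0(z)\le-r$ and $u_0\le d_z-r$. The second bound in {\bf(A3)}, for the path $-w'$, then gives $u_\tau^{w'}(x)\le-\frac r2$.

\medskip
Step 2. We construct the coupling. Fix $\vv>0$, and choose $N\ge4\kappa$ such that $\P({\rm Lip}(m)+\sigma\|B\|_1>N/4)\le\vv$. By self-similarity,
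\begin{equation}\label{2.4}
\P\big(\|\xi\|_\tau>N\tau^H/4\big)\le\vv,\qquad \tau\in(0,1].
\end{equation}
Let $\chi(t):=t\wedge1$ and
$$\tau_k:=(r_k/N)^{1/H},\qquad h_k(t):=Lr_k\,\chi(t/\tau_k)=LN\tau_k^H\chi(t/\tau_k).$$
Take $k$ so large that $r_k\le\bar r$, $\tau_k\le1$ and $K\subset[\tau_k,\infty)\times M$. Since $H\le\frac12$, we have $\kappa\sqrt{\tau_k}\le\kappa\tau_k^H\le r_k/4$. Hence, on the event $G_k:=\{\|\xi\|_{\tau_k}\le N\tau_k^H/4\}$, both $h_k+\xi$ and $h_k-\xi$ are $r_k$-steep at $\tau_k$. As $h_k$ is constant after $\tau_k$, Step 1 shows that on $G_k$ the pair $(\xi+h_k,\xi-h_k)$ is crossed at all times $t\ge\tau_k$.

Let $Z$ be either $\{w:\max_Ku^w=0\}$ or $\{w:\min_Ku^w=0\}$. It is closed in $\W$ by {\bf(A1)}, and we may assume that it is non-empty. On $G_k$, a zero of $u^{\xi-h_k}$ in $K$ forces $\max_Ku^{\xi+h_k}>0$, and a zero of $u^{\xi+h_k}$ in $K$ forces $\min_Ku^{\xi-h_k}<0$. So the two paths $\xi\pm h_k$ cannot both lie in $Z$. By \eqref{2.4},
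\begin{equation}\label{2.5}
\P(\xi\in Z)\le\vv+\sum_\pm\P\big(\xi\in Z,\ \xi\pm h_k\notin Z\big).
\end{equation}

\medskip
Step 3. We remove the drift by a change of measure. The Cameron--Martin norm $\|h\|_B$ of a path $h$ is the least constant $C$ such that $|\sum c_ih(t_i)|^2\le C^2\,{\rm Var}(\sum c_iB_{t_i})$ for all finite sums. With $\phi:=\sum c_i1_{[0,t_i]}$, this variance is a constant multiple of $\int_\R|\hat\phi(\lambda)|^2|\lambda|^{1-2H}\d\lambda$, see \cite{PT}. Since $\sum c_i\chi(t_i)=\int_0^1\phi(s)\d s$, the Parseval identity and the Cauchy--Schwarz inequality give, for every $H\in(0,1)$,
$$\|\chi\|_B^2\le C\int_\R(1\wedge\lambda^{-2})|\lambda|^{2H-1}\d\lambda<\infty.$$
By self-similarity, $\|\tau^H\chi(\cdot/\tau)\|_B=\|\chi\|_B$ for all $\tau>0$. Let $\mu$ be the law of $\xi$. By the Cameron--Martin theorem \cite[Section 2.4]{Bo}, the law of $\xi\pm h_k$ has a density $R_k^\pm$ with respect to $\mu$, and
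\begin{equation}\label{2.6}
\int(R_k^\pm)^2\,\d\mu=\exp\big[L^2N^2\|\chi\|_B^2/\sigma^2\big]=:C_\vv .
\end{equation}
This constant does not depend on $k$.

Metrize $\W$ by $\varrho(w,w'):=\sum_{j\ge1}2^{-j}(1\wedge\|w-w'\|_j)$, and let
$$U_k:=\{w:\ 0<\varrho(w,Z)\le\sup|h_k|\}.$$
Since $\sup|h_k|\to0$, we have $\mu(U_k)\to0$. Since $Z$ is closed, the conditions $\xi\in Z$ and $\xi\pm h_k\notin Z$ imply $\xi\pm h_k\in U_k$. Thus \eqref{2.5} and \eqref{2.6} yield
$$\P(\xi\in Z)\le\vv+\sum_\pm\int_{U_k}R_k^\pm\,\d\mu\le\vv+2\sqrt{C_\vv\,\mu(U_k)}.$$
Letting $k\to\infty$ and then $\vv\to0$ proves \eqref{2.1}.

\medskip
Step 4. Taking $K$ to be a point and using Fubini's theorem, we obtain the assertions on measure. Next, apply \eqref{2.1} to the closures of a countable base of relatively compact open subsets of $(0,\infty)\times M$. Almost surely, on each of these closures that contains a zero of $u$, the function $u$ takes both signs. This proves (1).

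Finally, suppose that $u_s$ vanishes on a ball $B(z,\rho)$. A uniformly continuous function on $M$ grows at most linearly, so $|u_s|\le\varphi\circ d_z$, where $\varphi(y):=C(y-\rho/2)^+$ and $C$ is large. By {\bf(A1)} and {\bf(A2)},
$$-\varphi\big(-S_t^{\theta_s\xi}(-d_z)(x)\big)\le u_{s+t}(x)\le\varphi\big(S_t^{\theta_s\xi}d_z(x)\big).$$
By continuity, both bounds vanish for $(t,x)$ near $(0,z)$. So $u$ vanishes on a non-empty open subset of $(0,\infty)\times M$, which (1) excludes. This proves (2).
\end{proof}

For Brownian forcing, the crossing can be attempted independently at each scale. This gives a rate.

\begin{thm}\label{T2}
Assume {\bf(A1)}--{\bf(A3)} and $\xi=\sigma W$. Let $\Gamma_0$ be $L$-porous at every scale $r\le r_*$, and put
$$\alpha:=\frac{\exp[-16L^2(4+\kappa^2/\sigma^2)]}{2\log(8L+9)}.$$
For every $t_0>0$ there is a constant $C$ such that
\begin{equation}\label{2.7}
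\P\big(|u_t(x)|<\delta\big)\le C\delta^\alpha,\qquad t\ge t_0,\ x\in M,\ \delta>0.
\end{equation}
\end{thm}

\begin{proof}
For a stopping time $T\le\infty$, the path $\xi':=\xi-2\xi_{\cdot\wedge T}$ has the same law as $\xi$. It equals $-\xi$ up to time $T$, and has the same increments as $\xi$ afterwards. Suppose that $(\xi,\xi')$ is crossed at $T$ with gap $\delta$ whenever $T\le t_0$. By Step 1 above, for $t\ge t_0$,
$$\P(u_t(x)>-\delta)=\P(u^{\xi'}_t(x)>-\delta)\le\P(u_t(x)\ge\delta)+\P(T>t_0).$$
Therefore
\begin{equation}\label{2.8}
\P(|u_t(x)|<\delta)\le\P(T>t_0).
\end{equation}

To construct $T$, let $\Lambda:=8L+9$ and $\gamma:=(32\kappa^2+128\sigma^2)^{-1}$. For $k\ge0$, put $r_k:=2\delta\Lambda^k$ and $s_k:=\gamma r_k^2$. Define $T_0:=0$ and
$$\eta^k:=\theta_{T_k}\xi,\qquad T_{k+1}:=T_k+\min\big\{s_k,\ \inf\{s:|\eta^k_s|\ge(L+1)r_k\}\big\}.$$
Summing geometric series, we get for every path
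\begin{equation}\label{2.9}
\|\xi\|_{T_k}\le r_k/8,\qquad T_{k+1}\le2\gamma r_k^2\le r_k^2/(16\kappa^2).
\end{equation}
Let $A_k$ be the event that $|\eta_s^k-Lr_ks/s_k|\le r_k/8$ for all $s\le s_k$. On $A_k$ we have $T_{k+1}=T_k+s_k$, and by \eqref{2.9} the path $\xi$ is $r_k$-steep at $T_{k+1}$. Also $A_k\in\F_{T_{k+1}}$, where $(\F_t)$ is the Brownian filtration. With $c:=Lr_k/(\sigma s_k)$, the strong Markov property and Girsanov's theorem give
\begin{align*}
\P(A_k|\F_{T_k})&=\e^{-c^2s_k/2}\,\E\big[\e^{-cW_{s_k}}1_{\{\|\sigma W\|_{s_k}\le r_k/8\}}\big]\\
&\ge\e^{-L^2/(2\sigma^2\gamma)}(1-64\sigma^2\gamma)\ \ge\ \tfrac12\e^{-L^2/(2\sigma^2\gamma)}=\alpha\log\Lambda.
\end{align*}
Here we replaced $\e^{-cW_{s_k}}$ by $\cosh(cW_{s_k})\ge1$, using symmetry, and applied Doob's inequality.

Let $R:=\min\{r_*,\bar r,\sqrt{t_0/(2\gamma)}\}$, and let $J$ be the first index with $r_J>R$. Define $T:=T_{k+1}$ for the first $k<J$ such that $A_k$ occurs, and $T:=\infty$ if there is no such $k$. If $T<\infty$, then $T\le t_0$, and by \eqref{2.3} the pair $(\xi,\xi')$ is crossed at $T$ with gap $r_k/2\ge\delta$. Moreover,
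$$\P(T>t_0)\le(1-\alpha\log\Lambda)^J\le\Lambda^{-\alpha J}\le(2\delta/R)^\alpha.$$
Together with \eqref{2.8}, this proves \eqref{2.7}.
\end{proof}

\section{Stochastic mean curvature flow}

Let $M=\R^n$ with $n\ge2$. Let $\nu\mapsto A(\nu)$ be a continuous map from the unit sphere to the non-negative symmetric matrices, with $A(\nu)\nu=0$. Put $F(p,X):=\tr[A(p/|p|)X]$, and consider
\begin{equation}\label{3.1}
\d u=F(\nn u,\nn^2u)\,\d t+|\nn u|\circ\d\xi_t.
\end{equation}
The choice $A(\nu)=I-\nu\otimes\nu$ gives mean curvature flow. Other choices give anisotropic flows.

We use the following facts on viscosity solutions of
\begin{equation}\label{3.2}
\partial_tu=F(\nn u,\nn^2u)+\lambda|\nn u|,\qquad\lambda\in\R,
\end{equation}
in the class of functions that are uniformly continuous on $[0,T]\times\R^n$; see \cite{CGG,GGIS,BSS,Gi}. Every $f\in\UC(\R^n)$ is the initial value of a solution. A subsolution which starts below a supersolution stays below it. A non-decreasing Lipschitz function of a solution is a solution. As usual, $F$ is replaced at $p=0$ by its semicontinuous envelopes $F^*$ and $F_*$. We call $\lambda$ the speed.

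For a polygonal path $w$, define $S_t^wf$ by solving \eqref{3.2} with $\lambda=\dot w$ on successive intervals. We recall, with proof, how to pass to continuous paths as in \cite{LS98}, since the same computation gives {\bf(A3)}. Write $f^{[r]}(x):=\max_{|y-x|\le r}f(y)$. The next lemma is a standard property of this sup-convolution.

\begin{lem}\label{L1}
Let $u$ be a subsolution with speed $\lambda$ on a time interval, and let $r\ge0$ be an affine function on that interval. Then $v_t:=u_t^{[r(t)]}$ is a subsolution with speed $\lambda+\dot r$.
\end{lem}

\begin{proof}
Let $\phi$ be smooth, and let $v-\phi$ have a local maximum at an interior point $(s,x)$. If $r(s)=0$, then $r\equiv0$ and there is nothing to prove. Otherwise write $v_s(x)=u_s(y)$, where $y=x+r(s)e$ and $|e|\le1$, and put $p:=\nn\phi(s,x)$. The function $(t,y')\mapsto u_t(y')-\phi(t,y'-r(t)e)$ has a local maximum at $(s,y)$. Hence, at $(s,x)$,
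$$\partial_t\phi-\dot r\,p\cdot e\le F^*(p,\nn^2\phi)+\lambda|p|.$$
On the closed ball with centre $y$ and radius $r(s)$ we have $v_s\ge u_s(y)=v_s(x)$. So $\phi(s,\cdot)$, restricted to this ball, has a local minimum at $x$, and $p\cdot(x'-x)\ge0$ for all $x'$ in the ball. If $p\ne0$, the choice $x'=y-r(s)p/|p|$ gives $p\cdot e\ge|p|$. Thus $p\cdot e=|p|$ in all cases, which proves the lemma.
\end{proof}

Let $\omega_f$ be the modulus of continuity of $f$. Let $w,w'$ be polygonal, and let $r\ge0$ be a constant with $r+w'-w\ge0$ on $[0,t]$. Lemma \ref{L1} and comparison, applied on successive intervals, give
\begin{equation}\label{3.3}
(S_t^wf)^{[r+w'_t-w_t]}\le S_t^{w'}\big(f^{[r]}\big)\le S_t^{w'}f+\omega_f(r).
\end{equation}
Take $r=\|w-w'\|_t$, exchange the two paths, and use comparison once more. This yields
\begin{equation}\label{3.4}
\|S_t^wf-S_t^{w'}g\|_\infty\le\|f-g\|_\infty+\omega_f(\|w-w'\|_t).
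\end{equation}
So $S^w$ extends by continuity to all $w\in\W$, and {\bf(A1)}, {\bf(A2)} and \eqref{3.4} pass to the limit. This extension is the pathwise solution of \eqref{3.1}. It commutes with translations, so $u_t$ is $1$-Lipschitz.

To check {\bf(A3)}, take $\kappa>0$ with $\kappa^2\ge2\max_\nu\tr A(\nu)$, and put $\rho(t,x):=(|x-z|^2+\kappa^2t)^{1/2}$. For $t>0$ we have $\nn^2\rho\le I/\rho$ and $\partial_t\rho=\kappa^2/(2\rho)$. Hence $-\rho$ is a subsolution with speed $0$, and $S_t^0(-d_z)\ge-\rho(t,\cdot)$. Apply \eqref{3.3} to the paths $0$ and $w$, with $r=-\underline w_t$. We obtain
\begin{equation}\label{3.5}
S_t^w(-d_z)(x)\ge\underline w_t-\Big\{\big[(|x-z|-w_t+\underline w_t)^+\big]^2+\kappa^2t\Big\}^{1/2},
\end{equation}
first for polygonal $w$ and then for all $w\in\W$. The same bound holds for $-S_t^{-w}(d_z)(x)$, because $f\mapsto-S_t^{-w}(-f)$ is the flow associated with $\nu\mapsto A(-\nu)$. This implies {\bf(A3)}.

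\begin{prp}\label{P1}
Let $\Gamma_0\subset\R^n$ be porous and $H\le\frac12$. Then the conclusions of Theorem $\ref{T1}$ hold for \eqref{3.1}; in particular, \eqref{1.2} holds almost surely. Moreover:
\begin{enumerate}
\item[$(1)$] Almost surely, the following is true for all sequences $f_j\to u_0$ uniformly and $w^j\to\xi$ in $\W$. The solutions $v^j:=S^{w^j}f_j$ satisfy $1_{\{v^j>0\}}\to1_{\{u>0\}}$ in $L^1_{loc}([0,\infty)\times\R^n)$, and $\{v^j=0\}\to\{u=0\}$ in the sense of Kuratowski in $(0,\infty)\times\R^n$.
\item[$(2)$] Let $\xi=\sigma W$, let $t>0$, and let $D$ be a ball. With $\alpha$ as in Theorem $\ref{T2}$, the Hausdorff measure $\mathcal H^{n-\alpha}(\Gamma_t\cap D)$ has finite expectation. There is a constant $C$ such that
$$\E\,\big|D\cap\big(\{u_t>0\}\,\triangle\,\{S_t^\zeta f>0\}\big)\big|\le C\delta^\alpha$$
for all $\delta>0$ and all random $f,\zeta$ with $\|f-u_0\|_\infty+\|\zeta-\xi\|_t<\delta$.
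\end{enumerate}
\end{prp}

\begin{proof}
We have verified the assumptions of Theorems \ref{T1} and \ref{T2}.

(1) By \eqref{3.4}, $v^j\to u$ locally uniformly. So the indicators converge outside the null set $\{u=0\}$, and limit points of zeros of $v^j$ are zeros of $u$. Conversely, $u$ takes both signs in every ball around one of its zeros in $(0,\infty)\times\R^n$. Hence $v^j$ has a zero in that ball for large $j$.

(2) By \eqref{3.4}, the symmetric difference lies in $\{|u_t|<\delta\}$, so the estimate follows from \eqref{2.7}. Next, let $N_\delta$ be the largest cardinality of a $2\delta$-separated subset of $\Gamma_t\cap D$. The open $\delta$-balls around its points are disjoint, and they lie in $\{|u_t|<\delta\}$ since $u_t$ is $1$-Lipschitz. Thus \eqref{2.7} gives $\E N_\delta\le C\delta^{\alpha-n}$ for $\delta\le1$. As $\mathcal H^{n-\alpha}(\Gamma_t\cap D)\le C\liminf_{\delta\to0}N_\delta\delta^{n-\alpha}$, Fatou's lemma finishes the proof.
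\end{proof}

For a smooth initial front, the restriction on $H$ disappears and the dependence on the data is Lipschitz, whatever singularities form later.

\begin{prp}\label{P2}
Let $\Gamma_0$ be a compact embedded $C^{1,1}$ hypersurface without boundary. Then Proposition $\ref{P1}$ holds for every $H\in(0,1)$, and its part $(2)$ holds with $\alpha=1$.
\end{prp}

\begin{proof}
Since $\Gamma_0$ has positive reach, there is $r>0$ such that for each $x$ some $z$ satisfies $|x-z|\le r\le|u_0(z)|$. Let $\beta:=\kappa^2/r$. If $\|w\|_\tau\le r/4$, then $\ell:=r-w_\tau+\underline w_\tau\ge r/2$, so that $(\ell^2+\kappa^2\tau)^{1/2}\le\ell+\beta\tau$. By \eqref{3.5},
$$r+S_\tau^w(-d_z)(x)\ge w_\tau-\beta\tau.$$
Arguing as for \eqref{2.3}, we see that $(w,w')$ is crossed at $\tau$ with gap $\delta$ if both $v=w$ and $v=-w'$ satisfy
\begin{equation}\label{3.6}
\|v\|_\tau\le r/4,\qquad v_\tau\ge\delta+\beta\tau.
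\end{equation}

In Step 2 of the proof of Theorem \ref{T1}, now take $\tau_k:=1/k$ and $h_k:=(N+\beta+1)\tau_k^H\chi(\cdot/\tau_k)$. For large $k$, on $G_k$ the paths $h_k\pm\xi$ satisfy \eqref{3.6} with $\tau=\tau_k$ and $\delta=\tau_k^H$. So \eqref{2.5} holds. Steps 3 and 4 apply for every $H\in(0,1)$, with $N+\beta+1$ in place of $LN$.

It remains to prove \eqref{2.7} with $\alpha=1$ when $\xi=\sigma W$. We may assume $\delta\le r/8$. Let $\vartheta$ be the exit time of $Y_s:=\xi_s-\beta s$ from $(-r/8,\delta)$, and put $c:=2\beta/\sigma^2$. Optional stopping for the martingales $\e^{cY}$ and $\xi$ gives
$$p:=\P(Y_\vartheta=-r/8)=\frac{\e^{c\delta}-1}{\e^{c\delta}-\e^{-cr/8}}\le C\delta,\qquad \beta\,\E\vartheta=-\E Y_\vartheta\le\frac{pr}8.$$
Let $t_1:=\min\{t_0,r/(8\beta)\}$. Put $T:=\vartheta$ if $\vartheta\le t_1$ and $Y_\vartheta=\delta$, and $T:=\infty$ otherwise. When $T<\infty$, the path $\xi$ satisfies \eqref{3.6} with $\tau=T$. Hence \eqref{2.8} gives $\P(|u_t(x)|<\delta)\le p+\E\vartheta/t_1\le C\delta$.
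\end{proof}

We end this section with a remark on the Allen--Cahn equation. The sharp interface limits in \cite{Fu,We} hold while the front is smooth. The global result of \cite{LS20} identifies the limit on $\{u>0\}$ and on $\{u<0\}$, but not on $\{u=0\}$. By Proposition \ref{P1} the last set is null. Hence any bounded family which converges pointwise to the two stable phases on the first two sets converges in $L^1_{loc}$, globally in time.

\section{Mean curvature flow with space-dependent noise}

Let $M=\T^n$ and $A(\nu)=I-\nu\otimes\nu$. Let $a>0$ be smooth and $b$ Lipschitz on $\T^n$, and consider
\begin{equation}\label{4.1}
\d u=\big\{F(\nn u,\nn^2u)+b(x)|\nn u|\big\}\d t+a(x)|\nn u|\circ\d\xi_t.
\end{equation}
The facts quoted after \eqref{3.2} also hold when $\lambda|\nn u|$ is replaced by $(b+\lambda a)|\nn u|$, see \cite{GGIS,BSS}. We still call $\lambda$ the speed, and define $S^w$ for polygonal paths as before.

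Let $d$ be the distance of the metric $a^{-2}|\d x|^2$. Derivatives and norms of vectors remain Euclidean. The Riemannian distance is used as a test function for level set flows in \cite{Il}, and for rough equations with quadratic Hamiltonians in \cite{FGLS}. Here it provides a substitute for Lemma \ref{L1}.

\begin{lem}\label{L2}
There are $C_0,\vv_0>0$ with the following property. Let $u,v$ be solutions on $[t_1,t_2]$ with speeds $\lambda,\lambda'$. Let $r:[t_1,t_2]\to(0,\vv_0]$ be $C^1$, with $\dot r+C_0r\le\lambda'-\lambda$. If the statement
$$u_t(x)\le v_t(y)\quad\text{whenever }d(x,y)\le r(t)$$
holds for $t=t_1$, then it holds for all $t\in[t_1,t_2]$.
\end{lem}

\begin{proof}
Near the diagonal, $d(x,y)^2=G(x,y-x)$, where $G(x,z)$ is smooth and comparable to $|z|^2$. Hence $\nn_xG$ and $\nn_x^2G$ are $O(|z|^2)$, and $\nn_x\nn_zG=O(|z|)$. Also $\nn^2(d^2)\ge2d\,\nn^2d$. So for some $\vv_0>0$, on the set $\{0<d<2\vv_0\}$ we have
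\begin{equation}\label{4.2}
\begin{gathered}
a(x)|\nn_xd|=a(y)|\nn_yd|=1,\qquad|\nn_xd+\nn_yd|\le Cd,\\
\nn^2d\,[\zeta,\zeta]\le C\big(d\,|\zeta_1|^2+|\zeta_1-\zeta_2|^2/d\big),\qquad\zeta=(\zeta_1,\zeta_2)\in\R^n\times\R^n.
\end{gathered}
\end{equation}

By continuity it suffices to consider $t<t_2$. Suppose that the conclusion fails. Then, for small $\eta>0$, the maximum $m_k$ of
$$u_t(x)-v_t(y)-\frac\eta{t_2-t}-k\big[(d(x,y)-r(t))^+\big]^4$$
decreases to a positive limit as $k\to\infty$. Let $(t,x,y)$ be a maximum point, and put $s:=(d(x,y)-r(t))^+$. Then $ks^4\le2(m_{k/2}-m_k)\to0$. For large $k$ it follows that $d(x,y)<2\vv_0$ and, by the hypothesis at $t_1$, that $t>t_1$.

Put $\Theta:=4ks^3$. Let $(p,-q)$ and $J$ be the gradient and the Hessian in $(x,y)$ of $k[(d-r)^+]^4$ at the maximum point. By the parabolic Crandall--Ishii lemma \cite[Theorem 8.3]{CIL}, for each $\vv>0$ there are symmetric matrices $X,Y$ with ${\rm diag}(X,-Y)\le J+\vv J^2$ and
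\begin{equation}\label{4.3}
\frac\eta{(t_2-t_1)^2}-\Theta\dot r\le F^*(p,X)-F_*(q,Y)+(b+\lambda a)(x)|p|-(b+\lambda'a)(y)|q|.
\end{equation}
If $s=0$, then $\Theta,p,q,J$ vanish and $X\le0\le Y$, which contradicts \eqref{4.3}.

If $s>0$, then $p=\Theta\nn_xd$ and $q=-\Theta\nn_yd$. By \eqref{4.2}, the last two terms in \eqref{4.3} add up to at most $\Theta(\lambda-\lambda'+Cd)$. Let $\Pi,\Pi'$ be the orthogonal projections onto $p^\perp,q^\perp$. By \eqref{4.2}, $|\Pi-\Pi'|\le Cd$. For the standard basis $(e_i)$, the vectors $\zeta^i:=(\Pi e_i,\Pi'e_i)$ are orthogonal to $\nn d$. Thus $J[\zeta^i,\zeta^i]=\Theta\,\nn^2d\,[\zeta^i,\zeta^i]\le C\Theta d$, and
$$F(p,X)-F(q,Y)=\sum_i{\rm diag}(X,-Y)[\zeta^i,\zeta^i]\le C\Theta d+O(\vv).$$
Let $\vv\to0$. With a constant $C_0$ depending only on $n,a,b$, and since $d=r+s$, we get
$$\frac\eta{(t_2-t_1)^2}\le\Theta(\dot r+\lambda-\lambda'+C_0d)\le C_0\Theta s=4C_0ks^4.$$
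This is false for large $k$.
\end{proof}

\begin{prp}
The solution map of \eqref{4.1} extends by continuity from polygonal paths to $\W$, and the extension satisfies {\bf(A1)}--{\bf(A3)}. Consequently, for every porous $\Gamma_0\subset\T^n$, the conclusions of Theorem $\ref{T1}$ hold when $H\le\frac12$, and \eqref{2.7} holds when $\xi=\sigma W$.
\end{prp}

\begin{proof}
Let $w,w'$ be polygonal with $\|w-w'\|_T\le\delta$, where $\delta>0$. Put
$$r(t):=3\delta\,\e^{C_0(T-t)}+\int_0^t\e^{-C_0(t-s)}\,\d(w'-w)_s,\qquad t\le T.$$
Integration by parts bounds the integral in absolute value by $2\delta$. So $0<r\le\vv_0$ if $\delta$ is small, depending on $T$. Apply Lemma \ref{L2} on successive intervals to $S^wf$ and $S^{w'}f+\omega_f(r(0))$, and then exchange the paths. This gives
$$\|S_t^wf-S_t^{w'}f\|_\infty\le\omega_f(3\delta\e^{C_0T}),\qquad t\le T.$$
The extension, {\bf(A1)} and {\bf(A2)} follow as in Section 3.

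For {\bf(A3)}, let $f:=-d_z$, and let $f_\vv$ be its mollification at scale $\vv\le1$. Then $f_\vv-C\vv-Ct/\vv$ is a subsolution with speed $0$ which starts below $f$. Choosing $\vv=\sqrt t$ gives $S_t^0f\ge f-C\sqrt t$ for $t\le1$. Now let $w$ be polygonal with $t+\|w\|_t\le\vv_1$, and put
$$r(s):=\eta+w_s-\underline w_t+C_0\vv_0(t-s),\qquad s\le t.$$
If $\vv_1\in(0,1]$ and $\eta>0$ are small, then $0<r\le\vv_0$, and hence $\dot r+C_0r\le\dot w$. Apply Lemma \ref{L2} to $S^0f$ and $S^wf+r(0)$, and let $\eta\to0$. We obtain
$$S_t^wf(x)\ge f(y)+\underline w_t-C\sqrt t-C_0\vv_0t\qquad\text{if }d(x,y)\le w_t-\underline w_t.$$
Choosing the best $y$ on a minimizing geodesic from $x$ to $z$ proves the first bound in {\bf(A3)}. It extends to continuous paths by polygonal interpolation. The second bound follows because $f\mapsto-S_t^{-w}(-f)$ is the flow with $-b$ in place of $b$.
\end{proof}

Our argument needs a single driving path with a positive amplitude. It does not cover a noise with several independent space-dependent modes.

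\section{Fattening for smoother noise and for non-porous fronts}

We return to \eqref{3.1} in $\R^n$, with $A(\nu)=I-\nu\otimes\nu$ and $\kappa^2=2(n-1)$. Both counterexamples use the fact that disjoint sets move independently.

\begin{lem}\label{L3}
Let $f,g\ge0$ be $1$-Lipschitz and $w\in\W$. If $S_t^wf\wedge S_t^wg=0$ for all $t\le T$, then $S_t^w(f\vee g)=S_t^wf\vee S_t^wg$ for all $t\le T$.
\end{lem}

\begin{proof}
Let $w'$ be polygonal with $\|w-w'\|_T\le\vv$. By \eqref{3.4}, $S^{w'}f\wedge S^{w'}g\le\vv$ up to time $T$. So near each point one of the solutions $(S^{w'}f-2\vv)^+$ and $(S^{w'}g-2\vv)^+$ vanishes identically. Their maximum is therefore a solution, and by uniqueness it equals $S^{w'}((f\vee g-2\vv)^+)$. Let $\vv\to0$.
\end{proof}

\begin{prp}\label{P5}
$(1)$ Let $H>\frac12$ and $u_0(x)=(|x_2|-|x_1|)/\sqrt2$, so that $\Gamma_0$ is porous. Almost surely, for all sufficiently small $t>0$,
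$$\Gamma_t\supset\big\{x:\ |x_1|\vee|x_2|\le\sqrt{t/(2\pi)}\big\}.$$

$(2)$ Let $\xi=\sigma W$. There are a compact set $\Gamma_0$ with empty interior and a time $t_*>0$ such that, for $u_0=d(\cdot,\Gamma_0)$, we have $\P(\Gamma_{t_*}\supset B(0,\frac12))\ge\frac12$.
\end{prp}

\begin{proof}
(1) Let $f_\pm:=(\pm x_2-|x_1|)/\sqrt2$ and $\psi(t,s):=\E|s+W_t|$. The function $\psi$ is convex in $s$, and
$$|\partial_s\psi|\le1,\qquad \psi\ge\sqrt{2t/\pi},\qquad \partial_t\psi=\tfrac12\partial_s^2\psi\le\frac{\partial_s^2\psi}{1+(\partial_s\psi)^2}.$$
So $(\pm x_2-\psi(t,x_1))/\sqrt2$ is a supersolution with speed $0$. By comparison and \eqref{3.4},
$$S_t^\xi f_\pm(x)\le\pm x_2/\sqrt2-\sqrt{t/\pi}+\|\xi\|_t.$$
Since $H>\frac12$, almost surely $\|\xi\|_t\le\frac12\sqrt{t/\pi}$ on some interval $[0,T]$ with $T>0$. For these $t$, the function $S_t^\xi(f_\pm^+)$ vanishes where $\pm x_2\le\sqrt{t/(2\pi)}$. As $u_0^+=f_+^+\vee f_-^+$, Lemma \ref{L3} shows that $u_t\le0$ where $|x_2|\le\sqrt{t/(2\pi)}$. The same argument for $-u$, which is driven by $-\xi$, shows that $u_t\ge0$ where $|x_1|\le\sqrt{t/(2\pi)}$.

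(2) The functions $\pm(d_z^2+\kappa^2t)^{1/2}$ are now solutions with speed $0$. By \eqref{3.4} and {\bf(A2)}, for $\eta,\rho>0$,
\begin{equation}\label{5.1}
\begin{split}
S_t^\xi\big((d_z-\eta)^+\big)&\le\big(d_z-\eta+\kappa\sqrt t+\|\xi\|_t\big)^+,\\
S_t^\xi\big((\rho-d_z)^+\big)&\le\big(\rho+\|\xi\|_t-(d_z^2+\kappa^2t)^{1/2}\big)^+.
\end{split}
\end{equation}
Let $f_0:=(|x|-1)^+$. By \eqref{5.1} there is $t_*>0$ such that $S^\xi_{t_*}f_0=0$ on $B(0,\frac12)$ with probability at least $\frac34$.

Fix a dense sequence in $B(0,1)$. We define $g_j:=(\rho_j-d_{z_j})^+$ and $f_j:=f_{j-1}\vee g_j$ by induction. Let $z_j$ be the first point of the sequence outside the support of $f_{j-1}$, and choose $\eta_j\in(0,2^{-j})$ with $f_{j-1}=0$ on $B(z_j,\eta_j)$. By scaling and Blumenthal's zero-one law, almost surely $\|\xi\|_s\le\kappa\sqrt s/2$ for arbitrarily small $s>0$. So we may choose $\rho_j\in(0,\eta_j/4)$ such that, with probability at least $1-2^{-j-2}$, some $s\in(0,t_*]$ satisfies
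$$\|\xi\|_s+\kappa\sqrt s\le\eta_j/4,\qquad \rho_j+\|\xi\|_s\le\kappa\sqrt s.$$
Consider this event, and note that $f_{j-1}\le(d_{z_j}-\eta_j)^+$. By \eqref{5.1}, for $t\le s$ the function $S_t^\xi f_{j-1}$ vanishes on $B(z_j,\eta_j/2)$, and $S_t^\xi g_j$ vanishes outside this ball. Moreover, $S_s^\xi g_j=0$. Lemma \ref{L3} gives $S_s^\xi f_j=S_s^\xi f_{j-1}$, and hence $S_{t_*}^\xi f_j=S_{t_*}^\xi f_{j-1}$.

The compact set $\Gamma_0:=\overline{B(0,1)}\setminus\bigcup_jB(z_j,\rho_j)$ has empty interior, and $f_j\to u_0=d(\cdot,\Gamma_0)$ uniformly. Thus $u_{t_*}=S_{t_*}^\xi f_0$ with probability at least $\frac34$, and (2) follows.
\end{proof}

\end{document}
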